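\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\undt}[1]{\underline{t}_{#1}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\title[Zeta-like multiple zeta values]{The classification of zeta-like multiple zeta values in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous d\'eterminons toutes les valeurs z\^eta multiples de Thakur qui sont des multiples rationnels de la valeur z\^eta de Carlitz de m\^eme poids. Le crit\`ere, valable pour tout corps fini, tout poids et toute profondeur, se lit sur les chiffres des indices. Il s'\'etend aux alg\`ebres de Tate.
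\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
We determine all the multiple zeta values of Thakur which are rational multiples of the Carlitz zeta value of the same weight, solving a problem of Lara Rodr\'iguez and Thakur. The criterion holds for every finite field, weight and depth, and is read off the digits of the indices. It extends to multiple zeta values in Tate algebras.
\end{abstract}

\section{Introduction}

Fix a power $q=p^e$ of a prime $p$ and put $A=\FF_q[\theta]$, $K=\FF_q(\theta)$ and $K_\infty=\FF_q((1/\theta))$, with absolute value $|\cdot|$. Let $A^+(d)$ be the set of monic polynomials of degree $d$. To a finite set $\Sigma$ we attach variables $\undt{\Sigma}=(t_i)_{i\in\Sigma}$, the map $\sigma_\Sigma(a)=\prod_{i\in\Sigma}a(t_i)$, and the sums
$$S_d(n;\sigma_\Sigma)=\sum_{a\in A^+(d)}\frac{\sigma_\Sigma(a)}{a^n},\qquad \zeta_A(n;\sigma_\Sigma)=\sum_{d\geq0}S_d(n;\sigma_\Sigma).$$
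We omit $\sigma_\Sigma$ when $\Sigma$ is empty. For a tuple $\fs=(s_1,\ldots,s_r)$ of positive integers, of {\em depth} $r$ and {\em weight} $w=s_1+\cdots+s_r$, we set
$$S_d(\fs)=\sum_{d=d_1>\cdots>d_r\geq0}S_{d_1}(s_1)\cdots S_{d_r}(s_r),\qquad S_{<d}(\fs)=\sum_{0\leq k<d}S_k(\fs).$$
The limit $\zeta_A(\fs)\in K_\infty$ of $S_{<d}(\fs)$ is Thakur's multiple zeta value. Neither $\zeta_A(\fs)$ nor $S_d(n)$, for $n\geq1$, ever vanishes \cite{THA}.

Thakur's analogue \cite{THA2} of Euler's identity $\zeta(2,1)=\zeta(3)$ reads
$$\zeta_A(1,q-1)=\frac{\zeta_A(q)}{\theta-\theta^q}.$$
Lara Rodr\'iguez and Thakur \cite{LT} call $\fs$ {\em zeta-like} if $\zeta_A(\fs)/\zeta_A(w)\in K$, and ask for all such tuples. If moreover $q-1$ divides $w$, then $\fs$ is called {\em Eulerian}. The following alternative \cite{CHA} shows what is at stake.

\begin{Theorem}[Chang]
Either $\fs$ is zeta-like, or $\zeta_A(\fs)$ and $\zeta_A(w)$ are algebraically independent over $K$.
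\end{Theorem}

Many zeta-like families were found in \cite{LT}, and further ones by Kuan and Lin \cite{KL} and Chen \cite{CHE}. It is harder to show that there are no others. Any given tuple can be tested with the algorithm of Chang, Papanikolas and Yu \cite{CPY}, or by reduction to Thakur's basis \cite{NGO,CCM,IKLNP}, but these procedures do not describe the set of solutions. Le and Ngo Dac \cite{LND} determined this set in the weights $w\leq q^2$. A list of all Eulerian tuples is conjectured in \cite{LT,CPY}. For the other weights no complete description seems to have been proposed; see the introduction of \cite{LT2}. In Tate algebras, Pellarin \cite[\S5]{PEL} showed that the natural candidates in weight two for a lift of Thakur's identity are not proportional to $\zeta_A(2;\sigma_\Sigma)$.

In this paper we solve the problem for all $q$, $w$ and $r$ (Theorem \ref{main}), and also in Tate algebras (Theorem \ref{tate}). The proof uses a deformation of the power sums $S_d(n)$ with a formal parameter $\eta$. This deformation is constant modulo $\eta^n$, and zeta values in Tate algebras allow us to locate where it ceases to be constant (Proposition \ref{key}). It turns out that $\fs$ is zeta-like exactly when $q-1$ divides $s_2,\ldots,s_r$ and all the power sums occurring in $\zeta_A(\fs)$ remain constant modulo $\eta^w$.

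\section{The result}

We write $\ell(n)$ for the sum of the digits of $n$ in base $q$.

\begin{Definition}
For $n\geq1$ we set
$$P(n)=\max_{0\leq i<e}\ p^{-i}\,q^{\left\lfloor\frac{\ell(p^in-1)}{q-1}\right\rfloor},$$
and we let $\mu(n)$ be the least multiple of $qP(n)$ which is $\geq n$.
\end{Definition}

As $\ell(qn-1)=\ell(n-1)+q-1$, the quantity to be maximized has period $e$ in $i$. Hence $P(pn)=pP(n)$, and on multiplying $n$ by a power of $p$ we may assume that the maximum is attained at $i=0$. One then sees that $P(n)$ is a power of $p$ and that
\begin{equation}\label{basic}
1\leq P(n)\leq n<\mu(n).
\end{equation}

\subsection{Thakur's multiple zeta values}

\begin{Theorem}\label{main}
A tuple $(s_1,\ldots,s_r)$ of depth $r\geq2$ and weight $w$ is zeta-like if and only if the following three conditions hold.
\begin{enumerate}[\rm (a)]
\item $q-1$ divides $s_2,\ldots,s_r$.
\item $w\leq q^{r-i+1}P(s_i)$ for $i=1,\ldots,r-1$.
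\item $w\leq\mu(s_r)$.
\end{enumerate}
\end{Theorem}

The necessity of (a) is due to Chang, Papanikolas and Yu \cite{CPY}, as is the assertion on $(s_2,\ldots,s_r)$ in the next corollary. The corollary proves Conjectures 4.1 and 4.3(3) of \cite{LT}.

\begin{Corollary}\label{restrictions}
If $(s_1,\ldots,s_r)$ is zeta-like, so are $(s_1,\ldots,s_{r-1})$ and $(s_2,\ldots,s_r)$. Moreover $w\geq q^{r-1}$, and $(q-1)s_i\leq s_{i+1}\leq(q^2-1)s_i$ for $i<r$.
\end{Corollary}

Call two tuples {\em equivalent} if one is the product of the other by a power of $p$. Conditions (a)--(c) depend only on the equivalence class.

\begin{Corollary}\label{lists}
Up to equivalence, the zeta-like tuples of depth $r\geq3$ are
\begin{enumerate}[\rm (I)]
\item $\bigl(q^n-N,(q-1)q^n,\ldots,(q-1)q^{n+r-2}\bigr)$, with $0\leq N<q^n$ and $\ell(N)<q$,
\item $\bigl(1,q^2-1,(q-1)q^2,\ldots,(q-1)q^{r-1}\bigr)$,
\item $\bigl(1,q(q-1),q^3-q^2+q-1\bigr)$.
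\end{enumerate}
Up to equivalence, the Eulerian pairs are
$$\bigl(q-1,(q-1)^2\bigr),\quad\bigl(q^n-1,(q-1)q^n\bigr),\quad\bigl((q-1)q^n,\,q^{n+2}-(q-1)q^n-1\bigr)$$
with $n\geq1$, together with $(1,3)$ and $(3,5)$ if $q=2$.
\end{Corollary}

These tuples were known to be zeta-like \cite{LT,CHE}. What is new is that the lists are complete.

\subsubsection{Example}
Depth two is much richer. For $q=4$, Theorem \ref{main} returns the $34$ classes of pairs of weight at most $64$ found numerically in \cite{LT}. Beyond that range, we have $P(8)=8$, $P(99)=4$ and $\mu(99)=112$, so that $\zeta_A(8,99)/\zeta_A(107)\in K$.

\subsection{Multiple zeta values in Tate algebras}

For $\Sigma=U_1\sqcup\cdots\sqcup U_r$ and positive integers $n_1,\ldots,n_r$ with sum $w$, Pellarin \cite{PEL3} defines
\begin{equation}\label{tatevalue}
\zeta_A\begin{pmatrix}\sigma_{U_1}&\cdots&\sigma_{U_r}\\ n_1&\cdots&n_r\end{pmatrix}=\sum_{d_1>\cdots>d_r\geq0}S_{d_1}(n_1;\sigma_{U_1})\cdots S_{d_r}(n_r;\sigma_{U_r}).
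\end{equation}
We set
$$P(n,m)=\max_{0\leq i<e}\ p^{-i}\,q^{\left\lfloor\frac{\ell(p^in-1)-p^im}{q-1}\right\rfloor},$$
and we let $\mu(n,m)$ be the least integral multiple of $qP(n,m)$ which is $\geq n$.

\begin{Theorem}\label{tate}
For $r\geq2$, the value \eqref{tatevalue} lies in $K(\undt{\Sigma})\,\zeta_A(w;\sigma_\Sigma)$ if and only if
\begin{enumerate}[\rm (a$'$)]
\item $n_i\equiv|U_i|\pmod{q-1}$ for $i=2,\ldots,r$,
\item $w\leq q^{r-i+1}P(n_i,|U_i|)$ for $i=1,\ldots,r-1$,
\item $w\leq\mu(n_r,|U_r|)$.
\end{enumerate}
\end{Theorem}

Condition (c$'$) fails whenever $n_r=1$ and $U_r\neq\emptyset$. This gives the linear independence result of \cite[\S5]{PEL}, without its restriction on the number of variables. On the other hand, the conditions hold for $(n_1,n_2)=(1,2q-1)$, $U_1=\emptyset$ and $|U_2|=1$.

\section{Deformations of power sums}

We use the notation
$$\theta_i=\theta^{q^i},\qquad l_d=\prod_{i=1}^d(\theta-\theta_i),\qquad D_i=\prod_{0\leq j<i}(\theta_i-\theta_j).$$
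The operator $\tau$ raises scalars to the $q$-th power and fixes the variables $t$ and $t_i$. For a tuple $\fs$ we put $w_i=s_i+\cdots+s_r$ and $w_{r+1}=0$.

\subsection{Terms and their variation}

A {\em term of weight $n$} is a sequence $f=(f_d)_{d\geq0}$ of the form $f_d=f(\theta_d)/l_d^n$, where $f(u)\in K[u]$ is a polynomial, necessarily unique. We set $o(f)=qn-(q-1)\deg_uf$. If $f\neq0$, there is $C>0$ with
$$|f_d|=C\,|\theta|^{-o(f)q^d/(q-1)}\quad\text{for all large }d.$$
Thus $f_d\to0$ if and only if $o(f)>0$. If $f_d$ has a non-zero limit, then $o(f)=0$, and so $q-1$ divides $n$.

Let $\gamma_i(u)=D_i^{-1}\prod_{j=1}^i(\theta_i-u^{q^j})$. By Anderson and Thakur \cite{AT},
$$E_d(x)=\sum_{i\geq0}\gamma_i(\theta_d)\,(x/l_d)^{q^i}$$
is the polynomial of degree $q^d$ which vanishes on the elements of $A$ of degree $<d$ and equals $1$ on $A^+(d)$. The logarithmic derivatives of $1-E_d$ and $E_d$ give
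$$\sum_{n\geq1}S_d(n)x^{n-1}=\frac{1/l_d}{1-E_d(x)},\qquad 1+\sum_{\substack{n\geq1\\ q-1\mid n}}S_{<d}(n)x^n=\frac{x/l_d}{E_d(x)}.$$
Hence $S(n)=(S_d(n))_d$ is a term of weight $n$. Its polynomial $H_n(u)$ is the coefficient of $x^{n-1}$ in $(1-\sum_i\gamma_i(u)x^{q^i})^{-1}$. If $q-1$ divides $n$, then $(S_{<d}(n))_d$ is also a term of weight $n$.

Now let $\eta$ be an indeterminate, and put
$$u_i=(\theta+\eta)^{q^i},\qquad X_d=\frac1{l_d}\prod_{i>d}\frac{\theta-u_i}{\theta-\theta_i}\in K[[\eta]].$$
The {\em deformation} and the {\em variation} of a term $f$ of weight $n$ are
$$\widehat f_d=f(u_d)X_d^n,\qquad \delta f_d=\widehat f_d-f_d\in\eta^{q^d}K[[\eta]].$$
Deformation commutes with products. It also obeys the following {\em transfer principle}. Suppose that a linear relation among terms of the same weight and their shifts $d\mapsto d+1$ holds for all large $d$, its coefficients being fixed rational functions of $\theta_d$. Then it holds for the deformations and all $d\geq0$, with $u_d$ in place of $\theta_d$. Indeed, the relation amounts to an identity in $K(u)$, and $X_d=(\theta-u_{d+1})X_{d+1}$.

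We call $\fs$ {\em regular} if $(S_{<d}(s_i,\ldots,s_r))_d$ is a term of weight $w_i$ for $i=2,\ldots,r$. These sequences have non-zero limits, so a regular tuple satisfies (a). For $\fs$ regular, $S(\fs)=(S_d(\fs))_d$ is a term of weight $w$ with $o(S(\fs))=o(S(s_1))$, and we define
$$V_d(\fs)=-\sum_{k\geq d}\delta S_k(\fs)\in K[[\eta]].$$
If $R$ and $f$ are terms of the same weight with $R_{d+1}-R_d=f_d$, the transfer principle gives $\delta R_d=-\sum_{k\geq d}\delta f_k$. Therefore, for a regular tuple $\fs=(a,\ft)$ of depth at least two,
\begin{equation}\label{rec}
\delta S_d(\fs)=S_{<d}(\ft)\,\delta S_d(a)+\widehat S_d(a)\,V_d(\ft).
\end{equation}

\begin{Lemma}\label{termwise}
Let $\fs$ be regular and $m\geq1$. If $\delta S_d(s_i)\equiv0\pmod{\eta^m}$ for all $i$ and all $d\geq r-i$, then $\delta S_d(\fs)\equiv V_d(\fs)\equiv0\pmod{\eta^m}$ for all $d\geq0$.
\end{Lemma}
\begin{proof}
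Use \eqref{rec} and induction on $r$, noting that $S_{<d}(\ft)=0$ for $d<r-1$.
\end{proof}

Up to normalization and an exchange of variables, the $V_0(\fs)$ are built from Taylor expansions at $t=\theta$ of Anderson--Thakur series. Such expansions have been studied for other purposes by Chang, Green and Mishiba \cite{CGM}, and compared with hyperderivatives in $\theta$ by Papanikolas and Maurischat (see \cite{MAU}).

\subsection{Two formulas for twisted power sums}

Let $\Sigma\neq\emptyset$, and put
$$\alpha(u)=\prod_{i\in\Sigma}(t_i-u),\qquad\beta_d=\prod_{0\leq j<d}\alpha(\theta_j),\qquad L=\left\lfloor\frac{|\Sigma|-1}{q-1}\right\rfloor.$$
The log-algebraicity theorem of Angl\`es, Pellarin and Tavares Ribeiro \cite[\S\S1, 4, 5]{APTR} says that
\begin{equation}\label{vk}
v_k:=\sum_{j=0}^k\frac{\beta_j}{D_j}\,\tau^j\bigl(S_{k-j}(1;\sigma_\Sigma)\bigr)\in A[\undt{\Sigma}],\qquad k\geq0.
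\end{equation}
The $j$-th summand has degree at most $|\Sigma|\frac{q^j-1}{q-1}-kq^j$ in $\theta$, so $v_k=0$ for $k>L$. We view $v_k=v_k(\theta)$ as a polynomial with coefficients in $\FF_q[\undt{\Sigma}]$. The series $\sum_jD_j^{-1}\tau^j$ and $\sum_jl_j^{-1}\tau^j$ are inverse to each other, and this remains true with $\alpha(\theta)\tau$ in place of $\tau$. Hence
\begin{equation}\label{logalg}
S_d(1;\sigma_\Sigma)=\sum_{k=0}^Lv_k(\theta_{d-k})\frac{\beta_{d-k}}{l_{d-k}},\qquad d\geq L.
\end{equation}

\begin{Lemma}\label{top}
For $i\in\Sigma$ we have
$$v_L(t_i)=\sum_{a\in A^+(L)}\sigma_{\Sigma\setminus\{i\}}(a).$$
Moreover,
$$\frac{d}{du}\,\frac{v_L(u)}{\alpha(u)}=-\frac1{\alpha(u)^2}\sum_{a\in A^+(L+1)}\sigma_\Sigma(a)\,a(u)^{q-2}.$$
\end{Lemma}
\begin{proof}
For the first formula, put $\theta=t_i$ in \eqref{vk}. This kills $\beta_j$ for $j\geq1$.

For the second, enlarge $\Sigma$ by $q-1$ elements, which replaces $L$ by $L+1$. Apply $\tau$ to \eqref{logalg} for the larger set, and then give the new variables the value $\theta$. We obtain, for large $d$,
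$$S_d(1;\sigma_\Sigma)=\frac1{\alpha(\theta)}\sum_{k=0}^{L+1}\widetilde v_k(\theta_{d-k+1})\frac{\beta_{d-k+1}}{l_{d-k}},$$
with $\widetilde v_k(u)\in A[\undt{\Sigma}][u]$. By the first formula, $\widetilde v_{L+1}(\theta)=\sum_{a\in A^+(L+1)}\sigma_\Sigma(a)a^{q-2}$.

Divide this expression and \eqref{logalg} by $\beta_{d-L+1}/l_{d-L}$. Both become rational functions of $u=\theta_{d-L}$, and in each of them all the summands except the last are functions of $u^q$. Therefore
$$\frac{v_L(u)}{\alpha(u)}-\frac{(\theta-u)\,\widetilde v_{L+1}(u)}{\alpha(\theta)\alpha(u)}\in K(\undt{\Sigma})(u^q).$$
Differentiating at $u=\theta$ gives the second formula at this point, hence identically, since $\theta$ is transcendental over $\FF_q(\undt{\Sigma})$.
\end{proof}

\subsection{The variation of a power sum}

We need a theorem of Sheats \cite{SHE}, in the form given by B\"ockle \cite[Theorem 1.2]{BOC}. For $m\geq1$ and $d\geq0$,
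\begin{equation}\label{sheats}
\sum_{a\in A^+(d)}a^m\neq0\quad\Longleftrightarrow\quad\ell(p^im)\geq(q-1)d\ \text{ for all }0\leq i<e.
\end{equation}
For an integer $h$, let $h^*$ be the least integer $\geq h$ which is not divisible by $q$.

\begin{Proposition}\label{key}
Let $n\geq1$, $d\geq0$, $Q=q^{d+1}P(n)$ and $h=\lceil n/Q\rceil$. Then
$$\delta S_d(n)\in\eta^{hQ}K[[\eta^Q]],$$
and the coefficient of $\eta^{h^*Q}$ in $\delta S_d(n)$ is non-zero. Moreover, $o(S(n))\geq qP(n)$.
\end{Proposition}

In particular $\delta S_d(n)\equiv0\pmod{\eta^n}$. Both assertions on $\delta S_d(n)$ extend to any sum $\sum_{k\geq d}c_k\,\delta S_k(n)$ with $c_k\in K$ and $c_d\neq0$, because the summands with $k>d$ are series in $\eta^{qQ}$ of order at least $n$.

\begin{proof}
As $H_{pn}=H_n^p$, the statements for $n$ and for $pn$ are equivalent. We may thus assume that $P(n)=q^j$ with $j=\lfloor\ell(n-1)/(q-1)\rfloor$. Then $\ell(p^in-1)<(q-1)(j+1)$ for $0\leq i<e$, and $Q=q^\kappa$ with $\kappa=j+d+1$.

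Choose $M$ with $q^M>h^*Q$ and $q^M\geq p^{e-1}n$, and write $N=q^M-n=\sum_{i<M}N_iq^i$ in base $q$. For $0\leq i<e$ we have
$$\ell(p^iN)=p^i-1+(q-1)M-\ell(p^in-1).$$
Take $|\Sigma|=\ell(N)$. Then $L=M-1-j$ and
\begin{equation}\label{digits}
\ell(p^iN)\geq p^i+(q-1)L,\qquad0\leq i<e.
\end{equation}

As in \cite[\S2.1]{PEL}, we apply $\tau^M$ to \eqref{logalg} and then give, for each $i$, the value $\theta_i$ to $N_i$ of the variables. We keep the names $\alpha$ and $v_k$ for the specialized polynomials, so that $\alpha(u)=\prod_{i<M}(\theta_i-u)^{N_i}$. For $c\geq L$ we get
\begin{equation}\label{special}
S_c(n)=\sum_{k=0}^Lv_k(\theta_{M+c-k})\,Z_{M+c-k},\qquad Z_m=\prod_{i=M}^{m-1}\frac{\alpha(\theta_i)}{\theta_M-\theta_{i+1}}.
\end{equation}
The sequence
$$Z_{M+c}=l_c^{-q^M}\prod_{i<M}\left(\frac{l_{c+M-1-i}}{l_{M-1-i}}\right)^{N_iq^i},\qquad c\geq0,$$
is a term $Z$ of weight $n$, and its growth shows that $o(Z)=q^M(q-|\Sigma|)$. By \eqref{special}, $H_n$ is the product of the polynomial of $Z$ by a rational function of $u^{q^{M-L}}$. Hence the positive integer $o(S(n))$ is divisible by $q^{M-L}=qP(n)$. This proves the last assertion.

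Let $\widehat Z_{M+c}$ be the deformation of $Z$. From the definition,
$$\widehat Z_M=X_0^{q^M}\prod_{i<M}\ \prod_{m\geq M-i}\left(\frac{\theta-\theta_m}{\theta-u_m}\right)^{N_iq^i}\in1+\eta^{q^M}K[[\eta^{q^M}]].$$
By the transfer principle, the recurrence
$$\widehat Z_m=\frac{\theta_M-u_{m+1}}{\alpha(u_m)}\,\widehat Z_{m+1}$$
holds for $m\geq M$. We use it to define $\widehat Z_m$ for $0\leq m<M$. The same principle turns \eqref{special} into
\begin{equation}\label{expansion}
\widehat S_d(n)=\sum_{m=\kappa}^{M+d}v_{M+d-m}(u_m)\,\widehat Z_m.
\end{equation}
The summands with $m\geq M$ lie in $K[[\eta^{q^M}]]$. Now $\theta_M-u_M=-\eta^{q^M}$, and $\alpha(u_i)$ has order $N_iq^i$ in $\eta$. So for $m<M$, $\widehat Z_m$ is a series in $\eta^{q^m}$ of exact order
$$q^M-\sum_{m\leq i<M}N_iq^i=q^m\lceil n/q^m\rceil.$$
This proves that $\delta S_d(n)\in\eta^{hQ}K[[\eta^Q]]$. Note that $h\equiv-N_\kappa\pmod q$.

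Suppose first that $q\nmid h$. Only the summand $m=\kappa$ of \eqref{expansion} contributes to the coefficient of $\eta^{hQ}$. As $N_\kappa\neq0$, one of the variables has received the value $\theta_\kappa$. By Lemma \ref{top}, the coefficient is
\begin{equation}\label{leading}
\bigl(\text{leading coefficient of }\widehat Z_\kappa\bigr)\cdot\sum_{a\in A^+(L)}a^{N-Q}.
\end{equation}
It is non-zero by \eqref{sheats} and \eqref{digits}, since $\ell(p^i(N-Q))\geq\ell(p^iN)-p^i$.

Suppose now that $q\mid h$, so that $N_\kappa=0$ and $\alpha(\theta_\kappa)\neq0$. The summands with $m>\kappa$ are series in $\eta^{qQ}$. The remaining one is the product of $(v_L/\alpha)(\theta_\kappa+\eta^Q)$ by a series in $\eta^{qQ}$ of exact order $hQ$. By Lemma \ref{top}, the coefficient of $\eta^{(h+1)Q}$ is a non-zero multiple of
$$\sum_{a\in A^+(L+1)}a^{N+(q-2)Q}.$$
The addition of $N$ and $(q-2)Q$ involves no carry in base $p$. Therefore
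$$\ell\bigl(p^i(N+(q-2)Q)\bigr)=\ell(p^iN)+q-1-p^i\geq(q-1)(L+1),$$
and \eqref{sheats} applies again.
\end{proof}

\subsection{Reduction at infinity}

Put $\|\sum_ic_i\eta^i\|=\sup_i|c_i||\theta|^i$. A series of norm at most $1$ has a reduction modulo $1/\theta$ in $\FF_q[[\eta/\theta]]$. We write $y=(\eta/\theta)^q$.

\begin{Lemma}\label{infinity}
We have $\|\widehat S_d(n)\|\leq|\theta|^{-dn}$. If $n=(q-1)J$ with $J$ an integer, the reduction of $\delta S_0(n)$ is
$$-(1+y)^{-J}\sum_{m\geq n/q}\binom Jmy^m.$$
\end{Lemma}
\begin{proof}
The series $\widehat S_d(n)$ is the coefficient of $x^{n-1}$ in $X_d/(1-\sum_i\gamma_i(u_d)(X_dx)^{q^i})$. We have $\|X_d\|=|l_d|^{-1}$ and
$$\log_{|\theta|}\|\gamma_i(u_d)\|\leq\sum_{j=1}^i\max(0,q^{d+j}-q^i)\leq q^i(\deg_\theta l_d-d).$$
Thus $\|\gamma_i(u_d)X_d^{q^i}\|\leq|\theta|^{-dq^i}$ for all $i\geq0$, which gives the bound.

Next, $X_0$ reduces to $\prod_{i\geq0}(1+y^{q^i})$, so $X_0^n$ reduces to $(1+y)^{-J}$. For $i\geq1$, $\gamma_i(u_0)$ reduces to $-y^{q^{i-1}}$, so $H_n(u_0)$ reduces to a polynomial in $y$ of degree $<n/q$. Since $\widehat S_0(n)\equiv1\pmod{\eta^n}$, this polynomial is $\sum_{m<n/q}\binom Jmy^m$.
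\end{proof}

In particular, the order of $\delta S_0(n)$ is at most $qJ$. By Proposition \ref{key} it is at least $\mu(n)$. Hence
\begin{equation}\label{even}
n\geq\frac{q-1}q\,\mu(n)\geq(q-1)P(n)\qquad\text{if }q-1\mid n.
\end{equation}
A power of $p$ which exceeds $(q-1)P(n)$ is a multiple of $qP(n)$. Therefore
\begin{equation}\label{power}
\text{if $q-1\mid n$, every power of $p$ greater than $n$ is at least $\mu(n)$.}
\end{equation}

\begin{Lemma}\label{last}
Let $\fs$ be regular of depth $r\geq2$, with $V_0(\fs)\equiv0\pmod{\eta^w}$. Write $s_r=(q-1)J$ and $\mu(s_r)=kqP(s_r)$.
\begin{enumerate}
\item If $m\geq s_r/q$ and $p\nmid\binom Jm$, then $w\leq qm$. In particular, $s_r\geq(q-1)(w-s_r)$.
\item If $k<q$, or if $q\mid k$ and $k\leq q^2$, then $w\leq\mu(s_r)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By \eqref{rec}, Lemma \ref{infinity} and induction on the depth, all the $V_d(\fs)$ have norm at most $1$, and $V_0(\fs)$ has the same reduction as
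$$(-1)^r\,\widehat S_0(s_1)\cdots\widehat S_0(s_{r-1})\,\delta S_0(s_r).$$
Each $\widehat S_0(s_i)$ has constant term $1$, so (1) follows from Lemma \ref{infinity}. The particular case is $m=J$.

For (2), write $\lfloor J/P(s_r)\rfloor=k+k'$. By \eqref{even} and \eqref{basic}, $0\leq k'<k/(q-1)$. Thus $k'=0$ if $k<q$, $k'<q$ if $k\leq q(q-1)$, and $k'<q^2$ if $k=q^2$. Under our hypotheses the addition of $k$ and $k'$ therefore has no carry in base $p$. By Lucas' theorem, (1) applies with $m=kP(s_r)$.
\end{proof}

\section{Zeta-like relations}

\subsection{A congruence satisfied by zeta-like tuples}

The proof of the next proposition follows that of \cite[Theorem 2.5.2]{CPY} as far as the difference equations \eqref{difference}. It rests on the series introduced in \cite{AT2}.

\begin{Proposition}\label{necessary}
Suppose that $\zeta_A(\fs)=c\,\zeta_A(w)$ with $c\in K$. Then $\fs$ is regular, $(S_{<d}(\fs)-cS_{<d}(w))_d$ is a term of weight $w$, and
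\begin{equation}\label{congruence}
V_0(s_i,\ldots,s_r)\equiv0\pmod{\eta^{w_i}},\qquad i=1,\ldots,r.
\end{equation}
\end{Proposition}
\begin{proof}
For $f\in K[u]$, let $f^\sharp\in\FF_q(t)[\theta]$ be obtained by the substitution $(\theta,u)\mapsto(t,\theta)$. The entire function $\Omega=(-\theta)^{-q/(q-1)}\prod_{i\geq1}(1-t/\theta_i)$ satisfies $\Omega=(t-\theta_1)\tau(\Omega)$. Hence $\tau^d(H_n^\sharp\Omega^n)$ takes the value $\Omega(\theta)^nS_d(n)$ at $t=\theta$. Put $\mathcal L_0=1$ and
$$\mathcal L_j=\sum_{d_1>\cdots>d_j\geq0}\ \prod_{i=1}^j\tau^{d_i}(H_{s_i}^\sharp\Omega^{s_i}),\qquad1\leq j\leq r,$$
$$\psi_j=\Omega^{w_{j+1}}\mathcal L_j\quad(0\leq j<r),\qquad\psi_r=\mathcal L_r-c^\sharp\sum_{d\geq0}\tau^d(H_w^\sharp\Omega^w).$$
With $\phi_j=(t-\theta_1)^{w_{j+1}}\tau(\psi_j)$, we have $\psi_0=\phi_0$ and
\begin{equation}\label{system}
\psi_j=\phi_j+H_{s_j}^\sharp\phi_{j-1}-\mathbf 1_{j=r}\,c^\sharp H_w^\sharp\phi_0,\qquad1\leq j\leq r.
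\end{equation}

Let $g\in\FF_q[t]$ be a common denominator of $c^\sharp H_w^\sharp$ and the $H_{s_j}^\sharp$. The functions $g^j\psi_j$ are entire, and their coefficients are algebraic over $K$ and lie in a finite extension of $K_\infty$; see \cite[\S2.3]{CPY}. By \eqref{system}, the vector $\psi$ formed by them satisfies $\tau^{-1}(\psi)=\Phi\psi$, where $\Phi$ has entries in $\overline K[t]$ and $\det\Phi$ is a power of $t-\theta$. For such a vector, every $\overline K$-linear relation among the entries of $\psi(\theta)$ is the value at $\theta$ of a $\overline K[t]$-linear relation among the entries of $\psi$ \cite[Theorem 3.1.1]{ABP}. Since $\psi_r(\theta)=0$, we obtain
\begin{equation}\label{lifted}
\sum_{j=0}^r\rho_{j+1}\psi_j=0,\qquad\rho_i\in\overline K(t),\quad\rho_{r+1}=1.
\end{equation}

For $N\geq1$, the summands of $\mathcal L_j$ with $d_j<N$ vanish at $\theta_N$, so $\mathcal L_j(\theta_N)=\mathcal L_j(\theta)^{q^N}\neq0$. Thus $\psi_0,\ldots,\psi_{r-1}$ have pairwise distinct orders of vanishing at every $\theta_N$. They are therefore linearly independent over $\overline K(t)$, and so are $\phi_0,\ldots,\phi_{r-1}$. Express \eqref{lifted} and its image under $\tau$ in terms of the $\phi_j$, and subtract. We find
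\begin{equation}\label{difference}
\frac{\tau(\rho_i)}{(t-\theta_1)^{w_i}}-\rho_i=H_{s_i}^\sharp\rho_{i+1}-\mathbf 1_{i=1}\,c^\sharp H_w^\sharp,\qquad1\leq i\leq r.
\end{equation}

We claim that $\rho_i\in(t-\theta)^{w_i}\FF_q(t)[\theta]$. Write $\rho_i=(t-\theta)^{w_i}\rho$. By descending induction on $i$, we have
$$F:=\tau(\rho)-(t-\theta)^{w_i}\rho\in\FF_q(t)[\theta].$$
If $\xi\notin\overline{\FF}_q$ were a pole of $\rho$, so would be $\xi^q,\xi^{q^2},\ldots$, which is impossible. After multiplying by a non-zero element of $\FF_q[t]$ we thus have $\rho\in\overline K[t]$ and $F\in A[t]$. Comparing the coefficients of the powers of $t$, from the highest one downwards, gives $\rho\in A[t]$. This proves the claim.

So $\rho_i=R_i^\sharp$ with $R_i\in(\theta-u)^{w_i}K[u]$. View $R_i$ as a term of weight $w_i$. It vanishes at $d=0$, and \eqref{difference} shows by descending induction that
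$$R_{i,d}=S_{<d}(s_i,\ldots,s_r)-\mathbf 1_{i=1}\,cS_{<d}(w).$$
This proves the first two assertions. Finally,
$$V_0(s_i,\ldots,s_r)-\mathbf 1_{i=1}\,cV_0(w)=\delta R_{i,0}=R_i(\theta+\eta)X_0^{w_i}\equiv0\pmod{\eta^{w_i}},$$
and $V_0(w)\equiv0\pmod{\eta^w}$ by Proposition \ref{key}.
\end{proof}

\subsection{The conditions of Theorem \ref{main} are necessary}

We prove by induction on $r\geq2$ that a regular tuple satisfying \eqref{congruence} satisfies (b) and (c). We have already seen that it satisfies (a).

\subsubsection{The case of $r=2$}
Let $\fs=(a,b)$. The products $\delta S_d(a)V_d(b)$ vanish modulo $\eta^w$, so \eqref{rec} and \eqref{congruence} give
\begin{equation}\label{two}
T_a:=\sum_{d\geq1}S_{<d}(b)\,\delta S_d(a)\ \equiv\ T_b:=\sum_{d\geq0}S_{<d+1}(a)\,\delta S_d(b)\pmod{\eta^w}.
\end{equation}
In both sums the first coefficient is $1$. Put
$$Q_a=q^2P(a),\quad h=\lceil a/Q_a\rceil,\qquad Q_b=qP(b),\quad k=\lceil b/Q_b\rceil.$$
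By Proposition \ref{key}, $T_a\in\eta^{hQ_a}K[[\eta^{Q_a}]]$ and the exponent $h^*Q_a$ occurs in $T_a$. Likewise $T_b\in\eta^{kQ_b}K[[\eta^{Q_b}]]$ and $k^*Q_b$ occurs in $T_b$. Recall that $kQ_b=\mu(b)>b$, and that $b\geq(q-1)a$ by Lemma \ref{last}.

\begin{Lemma}\label{hone}
We have $h=1$.
\end{Lemma}
\begin{proof}
Suppose that $h\geq2$. If $q\geq3$, then $h^*\leq(q-1)(h-1)$, so $h^*Q_a<(q-1)a\leq b$. This exponent occurs in $T_a$ and not in $T_b$, contradicting \eqref{two}.

Let $q=2$, and let $2^m\leq b<2^{m+1}$. As $\binom b{2^m}$ is odd, Lemma \ref{last} gives $w\leq2^{m+1}$. Hence $Q_a<a\leq2^m$, so $2^m/Q_a$ is an even integer $\geq h$, and
$$h^*Q_a\leq2^m+Q_a<w.$$
Thus $h^*Q_a$ occurs in $T_b$. As $h^*$ is odd, we get $Q_b\leq Q_a$; also $kQ_b\leq h^*Q_a$. If $Q_b<Q_a$, then $k^*Q_b<b+2Q_b<w$, and this exponent occurs in $T_b$ and not in $T_a$. So $Q_a=Q_b=2^\kappa$ with $\kappa<m$. From $2^m\leq b<kQ_b\leq2^m+2^\kappa$ we get $kQ_b=2^m+2^\kappa$. In particular $k$ is odd and $2^m<b<2^m+2^\kappa$. Since $\ell(b-1)=\kappa-1$, it follows that
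$$b=2^m+2^\kappa-2^\lambda-2^\nu\qquad\text{with }0\leq\lambda<\nu<\kappa.$$

We compute the coefficient $c$ of $\eta^{kQ_b}$ in $T_b$ by \eqref{leading}, with $M=m+1$. The non-zero digits of $N=2^{m+1}-b$ have positions $I=\{\lambda,\nu,\kappa,\kappa+1,\ldots,m-1\}$, and $L=|I|-1$. Expanding $\prod_{i\in I\setminus\{\kappa\}}x(\theta_i)$ and summing over $x\in A^+(L)$ gives the Vandermonde determinant of these $\theta_i$. Therefore
$$c=\frac{\prod_{\kappa<i\leq m}(\theta_{m+1}-\theta_i)}{\prod_{\kappa\leq i\leq m}\prod_{j\in I\setminus\{i\}}(\theta_j-\theta_i)}\prod_{\substack{i,j\in I\setminus\{\kappa\}\\ i<j}}(\theta_j-\theta_i).$$
Using $(\theta_j-\theta_i)^2=\theta_{j+1}-\theta_{i+1}$, this collapses to
$$c=\frac{(\theta_m-\theta_\kappa)(\theta_\nu-\theta_\lambda)}{(\theta_m-\theta_\lambda)(\theta_m-\theta_\nu)(\theta_\kappa-\theta_\lambda)(\theta_\kappa-\theta_\nu)}.$$
Hence $|c||\theta|^{kQ_b}=|\theta|^{2^\nu-2^\kappa}>|\theta|^{-a}$. But $c$ is also the coefficient of $\eta^{kQ_b}$ in $T_a$, by \eqref{two}, and $\|T_a\|\leq|\theta|^{-a}$ by Lemma \ref{infinity}. This is a contradiction.
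\end{proof}

By Lemma \ref{hone}, $T_a$ has exact order $Q_a$. Then \eqref{two} forces $Q_a>b$, and \eqref{power} gives $Q_a\geq kQ_b$. So (b) will follow from (c). Suppose that (c) fails, that is, $kQ_b<w$.

If $q\nmid k$, then $T_b$ has exact order $kQ_b$, whence $kQ_b=Q_a$. So $k$ is a power of $p$ smaller than $q$, contradicting Lemma \ref{last}(2).

If $q\mid k$, the same lemma gives $k>q^2$, whence $Q_a>q^2Q_b$. The exponent $(k+1)Q_b$ then occurs in $T_b$ and not in $T_a$. Hence $w\leq(k+1)Q_b$, and $P(a)\leq a<2Q_b$. As $P(a)$ and $Q_b$ are powers of $p$, we get $P(a)\leq Q_b$, that is, $Q_a\leq q^2Q_b$. This contradiction settles the case $r=2$.

\subsubsection{The case of $r\geq3$}
Write $\fs=(a,\ft)$ and $\mu=\mu(s_r)$. By induction, $\ft$ satisfies (a)--(c). In view of \eqref{power},
\begin{equation}\label{inner}
q^{r-i+1}P(s_i)\geq\mu,\qquad2\leq i<r.
\end{equation}
By \eqref{even} and condition (c) for $\ft$, we have $(q-1)P(s_{r-1})\leq s_{r-1}\leq\mu-s_r<qP(s_r)$. Since $p(q-1)\geq q$, this implies
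\begin{equation}\label{monotone}
P(s_{r-1})\leq P(s_r).
\end{equation}
Thus $\mu\leq q^2P(s_r)$ by \eqref{inner}, and Lemma \ref{last}(2) yields $w\leq\mu$. This is (c), and \eqref{inner} gives (b) for $i\geq2$.

By Proposition \ref{key}, \eqref{inner} and Lemma \ref{termwise}, all the $V_d(\ft)$ vanish modulo $\eta^w$. So \eqref{rec} and \eqref{congruence} give
$$\sum_{d\geq r-1}S_{<d}(\ft)\,\delta S_d(a)\equiv0\pmod{\eta^w}.$$
The first coefficient is $\prod_{i=2}^rS_{r-i}(s_i)\neq0$. With $Q=q^rP(a)$ and $h=\lceil a/Q\rceil$, Proposition \ref{key} shows that $w\leq h^*Q$. On the other hand, \eqref{even} and \eqref{inner} give
$$s_{r-1}+s_r\geq\frac{q-1}{q^2}\,\mu+\frac{q-1}q\,\mu\geq(1-q^{-2})\,w,$$
so that $w\geq q^2a>4(h-1)Q$. Hence $4(h-1)<h+1$. Therefore $h=h^*=1$ and $w\leq Q$, which is (b) for $i=1$.

\subsection{The conditions of Theorem \ref{main} are sufficient}

We extend terms by zero to negative indices.

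\begin{Lemma}\label{pade}
Let $f,g$ be non-zero terms of weight $w$ with $\delta f_d\equiv\delta g_d\equiv0\pmod{\eta^w}$ for all $d\geq0$. Let $B\geq0$ be an integer with $q^B\min(o(f),o(g))>w$. Then there are $x_k,y_k\in K$, not all zero, such that
\begin{equation}\label{recurrence}
\sum_{k=0}^B(x_kf_{d-k}+y_kg_{d-k})=0\qquad\text{for all }d\geq0.
\end{equation}
\end{Lemma}
\begin{proof}
Call $G_d$ the left-hand side. There are $2B+2$ unknowns, so we can choose them, not all zero, with $G_0=\cdots=G_{2B}=0$. Consider the polynomial
$$G(v)=\sum_{k=0}^B\bigl(x_kf(v^{q^{B-k}})+y_kg(v^{q^{B-k}})\bigr)\prod_{i=B-k+1}^B(\theta-v^{q^i})^w.$$
The choice of $B$ gives
$$\deg G\leq\frac{wq^{B+1}-\min(o(f),o(g))}{q-1}<\sum_{d=0}^{2B}wq^{B-d}.$$
For $d\geq0$, substitute $v=(\theta+\eta)^{q^{d-B}}\in\overline K[[\eta^{1/q^B}]]$ and multiply by $X_d^w$. A summand with $k\leq d$ becomes $x_k\widehat f_{d-k}+y_k\widehat g_{d-k}$. A summand with $k>d$ contains the factor $(\theta-u_0)^w=(-\eta)^w$. Hence
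$$X_d^w\,G\bigl(\theta^{q^{d-B}}+\eta^{q^{d-B}}\bigr)\equiv G_d\pmod{\eta^w}.$$
For $0\leq d\leq2B$, the polynomial $G$ thus vanishes at $\theta^{q^{d-B}}$ to order at least $wq^{B-d}$. It has more zeros than its degree, so $G=0$. The congruence then gives $G_d=0$ for all $d$.
\end{proof}

\subsubsection{End of proof of Theorem \ref{main}}\label{endproof}
Let $\fs=(a,\ft)$ satisfy (a)--(c). We argue by induction on $r$, and first check that $\fs$ is regular. By (a), $(S_{<d}(w_2))_d$ is a term of weight $w_2$, which suffices if $r=2$. If $r\geq3$, then $\ft$ satisfies (a)--(c) and so is zeta-like. Proposition \ref{necessary} then shows that $\ft$ is regular and that $(S_{<d}(\ft))_d$ is a term of weight $w_2$.

By (b), (c) and Proposition \ref{key}, we have $\delta S_d(s_i)\equiv0\pmod{\eta^w}$ for $d\geq r-i$. By Lemma \ref{termwise}, we may apply Lemma \ref{pade} to $f=S(\fs)$ and $g=S(w)$. We obtain $x,y\in K[z]$, not both zero, with
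$$x(z)\sum_{d\geq0}S_d(\fs)z^d+y(z)\sum_{d\geq0}S_d(w)z^d=0.$$
After division by a power of $z-1$, we may assume that $x(1)$ and $y(1)$ are not both zero. Then $x(1)\zeta_A(\fs)+y(1)\zeta_A(w)=0$, and $x(1)\neq0$ because $\zeta_A(w)\neq0$. So $\fs$ is zeta-like. \qed

\section{Further properties of zeta-like tuples}

\begin{proof}[Proof of Corollary \ref{restrictions}]
By (c) and \eqref{even} we have
\begin{equation}\label{prefix}
s_1+\cdots+s_{r-1}\leq w/q.
\end{equation}
Tuples of depth one are zeta-like. If $r\geq3$, conditions (a)--(c) clearly pass to $(s_2,\ldots,s_r)$. They pass to $(s_1,\ldots,s_{r-1})$ by \eqref{prefix} and (b), since $qP(s_{r-1})\leq\mu(s_{r-1})$. Iterating \eqref{prefix} gives $w\geq q^{r-1}$. Finally each pair $(s_i,s_{i+1})$ is zeta-like, so $qs_i\leq s_i+s_{i+1}\leq q^2P(s_i)\leq q^2s_i$.
\end{proof}

\begin{Lemma}\label{digitlemma}
Let $n=q^{j+1}-N$ with $0\leq N<q^{j+1}$.
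\begin{enumerate}
\item We have $P(n)\geq q^j$ if and only if $\ell(N)<q$.
\item If $q-1$ divides $n$, then $P(n)\geq q^{j-1}$ if and only if $\ell(N)\leq q$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $0\leq i<e$ we have $\ell(p^in-1)=p^i-1+(q-1)(j+1)-\ell(p^iN)$. So, for $c\in\{0,1\}$, the inequality $P(n)\geq q^{j-c}$ means that
$$\ell(N)\leq(q-1)(c+1)\quad\text{or}\quad\ell(p^iN)\leq p^i-1+(q-1)c\ \text{ for some }0<i<e.$$
Since $\ell(N)=\ell(qN)\leq p^{e-i}\ell(p^iN)$, we get (1). For (2), use in addition that $\ell(p^iN)\equiv p^i\pmod{q-1}$ for $0\leq i<e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lists}]
The listed tuples are zeta-like by \cite{LT,CHE}; this can also be checked with Theorem \ref{main}. Conversely, let $\fs$ be an Eulerian pair, or a zeta-like tuple of depth $r\geq3$. In both cases $q-1$ divides $a=s_{r-1}$ and $b=s_r$, and the argument for \eqref{monotone} gives $P(a)\leq P(b)$. Replace $\fs$ by an equivalent tuple with $P(a)=q^j$ and $j\geq r$.

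By (b) and \eqref{prefix}, $a\leq q^{j+1}$, and equality is excluded since $P(q^{j+1})=q^{j+1}$. The digit sum of $q^{j+1}-a$ is positive, smaller than $q$, and congruent to $1$ modulo $q-1$. Hence $a=q^{j+1}-q^m$ with $m\leq j$. Now $\mu(b)$ is a multiple of $q^{j+1}$, and by \eqref{prefix} and \eqref{power},
$$(q-1)q^{j+1}\leq qa\leq q(w-b)\leq w\leq\mu(b)\leq q^{j+2}.$$
If $\mu(b)=(q-1)q^{j+1}$, then $r=2$ and $\fs=q^j(q-1,(q-1)^2)$.

Otherwise $\mu(b)=q^{j+2}$. Write $b=q^{j+2}-N'$. By (c), \eqref{even} and Lemma \ref{digitlemma}(2), we have $(q-1)q^j\leq w-b\leq N'\leq q^{j+1}$ and $\ell(N')\leq q$. Also $N'\equiv1\pmod{q-1}$. If $N'=(q-1)q^j$, then $q=2$ and $\fs=2^j(1,3)$. If not, then $N'=(q-1)q^j+q^{m'}$ with $m'\leq j$, and (c) reads
\begin{equation}\label{room}
s_1+\cdots+s_{r-2}\leq q^m+q^{m'}-q^j.
\end{equation}
For $r=2$ this means that $m'=j$, or $m=j$, or $q=2$ and $m=m'=j-1$. These cases give the remaining Eulerian pairs.

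Let $r\geq3$ and $n=j+3-r$. For $i<r$, (b) and \eqref{power} give $s_i\geq P(s_i)\geq q^{n+i-2}$, while iterating \eqref{prefix} gives $s_1+\cdots+s_i\leq q^{n+i-1}$. By Lemma \ref{digitlemma}(1), $s_i=q^{n+i-1}-N_i$ with $\ell(N_i)<q$. For $2\leq i<r$ we have
$$N_i\geq s_1+\cdots+s_{i-1}\geq q^{n+i-3},$$
the last inequality being strict if $i\geq3$, and $N_i$ is a power of $q$ as above. So $N_i=q^{n+i-2}$, unless $i=2$ and $s_1=N_2=q^{n-1}$. In the same way \eqref{room} forces $m'=j$, unless $r=3$, $m=j$ and $s_1=q^{m'}=q^{j-1}$. The tuple is of type (I) if neither exception occurs, of type (II) if the first occurs, and of type (III) if the second occurs.
\end{proof}

\section{Zeta-like relations over $K(\undt{\Sigma})$}

We deduce Theorem \ref{tate} by the specialization and density arguments of \cite[\S\S2.1, 5]{PEL}.

\begin{proof}[Proof of Theorem \ref{tate}]
Fix a large integer $C$. For pairwise distinct integers $k_j\geq C$ ($j\in\Sigma$) and $N\geq\max_jk_j$, let $\operatorname{ev}$ be the map $\tau^N$ followed by the substitution $t_j=\theta_{N-k_j}$. For $F\in K[\undt{\Sigma}]$ we have $\operatorname{ev}(F)=F\bigl((\theta^{q^{-k_j}})_j\bigr)^{q^N}$. The set of these points contains a product of infinite sets, so a polynomial killed by every $\operatorname{ev}$ is zero.

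By \cite[Proposition 3]{PEL}, $\operatorname{ev}$ sends the entire functions \eqref{tatevalue} and $\zeta_A(w;\sigma_\Sigma)$ to $\zeta_A(\fs)$ and $\zeta_A(w')$, where
$$s_i=q^Nn_i-\sum_{j\in U_i}q^{N-k_j},\qquad w'=s_1+\cdots+s_r.$$
For $0\leq c<e$ we have $\ell(p^cs_i-1)=\ell(p^cn_i-1)+(q-1)N-p^c|U_i|$. Therefore
$$P(s_i)=q^NP(n_i,|U_i|),\qquad\text{and likewise}\quad P(w')=q^NP(w,|\Sigma|).$$
Also $0\leq n_i-q^{-N}s_i\leq|\Sigma|q^{-C}$. So, for $C$ large enough and any $\operatorname{ev}$, conditions (a$'$)--(c$'$) are equivalent to conditions (a)--(c) for $\fs$.

Suppose that \eqref{tatevalue} is a $K(\undt{\Sigma})$-multiple of $\zeta_A(w;\sigma_\Sigma)$. Choose $\operatorname{ev}$ which does not kill the denominator of the ratio. Then $\fs$ is zeta-like, and Theorem \ref{main} gives (a$'$)--(c$'$).

Conversely, assume (a$'$)--(c$'$). Let $f_d\in K[\undt{\Sigma}]$ be the part of \eqref{tatevalue} with $d_1=d$, and let $g_d=S_d(w;\sigma_\Sigma)$. Their images under $\operatorname{ev}$ are $S_d(\fs)$ and $S_d(w')$. By Proposition \ref{key},
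$$o(S(\fs))\geq q^{N+1}P(n_1,|U_1|),\qquad o(S(w'))\geq q^{N+1}P(w,|\Sigma|),$$
whereas $w'\leq q^Nw$. Hence Lemma \ref{pade} applies as in \S\ref{endproof}, with an integer $B$ independent of $\operatorname{ev}$. Consider the matrix with $2B+2$ columns whose rows are $(f_{d-k},g_{d-k})_{0\leq k\leq B}$, for $d\geq0$. Its maximal minors are killed by every $\operatorname{ev}$, so they vanish. Thus \eqref{recurrence} has a non-trivial solution with $x_k,y_k\in K[\undt{\Sigma}]$. We conclude as in \S\ref{endproof}, by evaluating at $z=1$ in the Tate algebra, where $\zeta_A(w;\sigma_\Sigma)\neq0$.
\end{proof}

\begin{Remark}
The proof also computes the ratio $\zeta_A(\fs)/\zeta_A(w)$ of a zeta-like tuple. By Lemma \ref{pade}, it is obtained from any non-zero solution of $2B+1$ linear equations in the power sums of degree at most $2B$, as soon as $q^B>w$.
\end{Remark}

\end{document}
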